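\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fg}{\mathfrak g}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cB}{\mathcal B}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Var}{Var}

\begin{document}
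\title[Zero-range processes and the KPZ fixed point]{Equilibrium fluctuations of totally asymmetric zero-range processes converge to the KPZ fixed point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the totally asymmetric zero-range process with an arbitrary nondecreasing jump rate. At every density where the flux has nonzero curvature, we show that the stationary height function converges to the KPZ fixed point. The rate may also vary with the scaling parameter, so that the result covers the whole range between a fixed rate and the high-temperature regime in which Hayashi derived the stochastic Burgers equation. For concave rates we also treat deterministic initial conditions. The proof rests on a vanishing viscosity estimate that is uniform in the scaling parameter.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the large-scale behavior of one-dimensional random interfaces. The basic continuum model is the Kardar-Parisi-Zhang (KPZ) equation \cite{KPZ}, which we normalize as
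\begin{equation}\label{KPZ}
\partial_t h=\eps\,\partial_x^2h+\tfrac14(\partial_xh)^2+2\sqrt\eps\,\dot W .
\end{equation}
Here $\eps>0$ is the viscosity and $\dot W$ is a space-time white noise. The slope $u=\partial_xh$ solves the stochastic Burgers equation
\begin{equation}\label{SBE}
\partial_t u=\eps\,\partial_x^2u+\tfrac14\partial_xu^2+2\sqrt\eps\,\partial_x\dot W .
\end{equation}
Two kinds of universality are expected. \emph{Weak universality} says that a microscopic system converges to \eqref{SBE} when its nonlinearity is sent to zero at a critical rate. \emph{Strong universality} says that a system with a fixed nonlinearity converges, under the $1:2:3$ scaling of height, space and time, to the KPZ fixed point of \cite{MQR}. This process is also the limit of \eqref{KPZ} as $\eps\to0$, see \cite{QS,Vi,Wu}.

In equilibrium, weak universality is well understood. After the first result \cite{BG}, the energy solutions of \cite{GJ}, whose uniqueness was proved in \cite{GP}, gave a general method, and it was applied to weakly asymmetric zero-range processes in \cite{GJS}. Hayashi \cite{Ha} studied totally asymmetric zero-range processes with rate $\beta^{-1}G(\beta k)$, and derived the stochastic Burgers equation on the spatial scale $n$ when $\beta=n^{-1/2}$. The same high-temperature regime is used for oscillator chains in \cite{GH}. Much less is known about strong universality. It has been proved for exactly solvable models, such as TASEP \cite{MQR} and ASEP \cite{ACH}, and for certain small perturbations of solvable models \cite{QS,DZ,Ra}. Among zero-range processes, the Baik-Rains limit of the stationary current is known for the solvable rates which correspond to TASEP \cite{FS} and $q$-TASEP \cite{IS}. For other fixed rates, the best result we know is that of Bal\'azs, Komj\'athy and Sepp\"al\"ainen \cite{BKS}. They obtained the order $t^{1/3}$ of the fluctuations, without a limit law, when the rate is concave and its increments decay geometrically. A comparable result for interacting diffusions is in \cite{LNS}.

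In this paper we prove strong universality in equilibrium for totally asymmetric zero-range processes. For a fixed rate we assume only that it is nondecreasing and that the flux has nonzero curvature at the given density. For the rates of \cite{Ha} with $G''(0)\ne0$, we obtain the KPZ fixed point however slowly $\sqrt n\beta$ diverges. When the rate is concave, we also treat deterministic initial profiles with a continuous limit, including the flat one. The step initial condition and processes with jumps in both directions are not covered.

Our method deduces strong universality from weak universality. We regard each site as a queue which turns arrival times into departure times, and we add viscosity by letting these times diffuse between consecutive sites. A large enough viscosity puts the system in the weak regime. The main point is an exact formula for the derivative of an expectation in the viscosity (Theorem \ref{thm:formula}). It shows that a macroscopic viscosity $\eps$ changes expectations by $O(\sqrt\eps)$, uniformly in $n$. This is a stochastic counterpart of Kuznetsov's estimate \cite{Ku} for scalar conservation laws, and its derivation is in the spirit of Evans' adjoint method \cite{Ev}. The idea of comparing two evolutions with a common invariant measure comes from Quastel and Sarkar \cite{QS}. Exact solvability enters only through the known results recalled in Subsection \ref{sub:fp}.

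\section{Main results}

\subsection{KPZ fixed point and stationary energy solution}\label{sub:fp}
Let $\mathcal L$ be the directed landscape \cite{DOV}. For a continuous function $f$ of at most linear growth, the KPZ fixed point started from $f$ is given by $\fh(0,x;f)=f(x)$ and
\[
\fh(t,x;f)=\sup_{y\in\R}\{f(y)+\mathcal L(y,0;x,t)\},\qquad t>0,
\]
see \cite{MQR,NQR}. For fixed $(t,x)$, the function $y\mapsto\mathcal L(y,0;x,t)+y^2/(2t)$ is almost surely bounded above \cite[Corollary 10.7]{DOV}. Hence
\begin{equation}\label{contfp}
\fh(t,x;f_k)\to\fh(t,x;f)\quad\text{if $f_k\to f$ locally uniformly and }\sup_{k,y}\frac{|f_k(y)|}{1+|y|}<\infty .
\end{equation}
We write $\fh(t,x)$ when $f$ is a two-sided Brownian motion of variance $2$, independent of $\mathcal L$. We use the following known properties of this process. Its law is invariant under $x\mapsto-x$, and $\partial_x\fh(t,\cdot)$ is a white noise of variance $2$ for each $t$. The variable $t^{-1/3}\fh(t,0)$ has the Baik-Rains distribution \cite{CFS}, which has mean zero \cite{BR}. Finally, $x\mapsto\fh(t,x)-\fh(0,x)$ is stationary and ergodic, because $\mathcal L$ is mixing under spatial shifts \cite{BSS}.

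Fix an even, nonnegative $\iota\in C_c^\infty(\R)$ of integral one and put $\iota_\delta=\delta^{-1}\iota(\cdot/\delta)$. For $\varphi\in\cS(\R)$ let
\[
\Theta_\delta(u;\varphi)=\int\varphi'(y)\,u(\iota_\delta(\cdot-y))^2\,dy .
\]
We write $\|\cdot\|$ for the norm of $L^2(\R)$.

\begin{definition}[{\cite[Remark 2.7]{GP}}]\label{def:energy}
A continuous $\cS'(\R)$-valued process $u$ is a stationary energy solution of \eqref{SBE} if there is a continuous $\cS'(\R)$-valued process $\cB$ such that, for all $\varphi\in\cS(\R)$:
\begin{enumerate}
\item each $u_s$ is a white noise of variance $2$;
\item $\cB_s(\varphi)=-\frac14\lim_{\delta\to0}\int_0^s\Theta_\delta(u_r;\varphi)dr$, and this process has zero quadratic variation;
\item $u_s(\varphi)-u_0(\varphi)-\eps\int_0^su_r(\varphi'')dr-\cB_s(\varphi)$ is a martingale in the filtration of $(u,\cB)$, with quadratic variation $4\eps\|\varphi'\|^2s$;
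\item for each $S>0$, the pair $(u_{S-s},\cB_{S-s}-\cB_S)_{s\le S}$ also satisfies (3).
\end{enumerate}
\end{definition}

\begin{proposition}[\cite{GP,Wu}]\label{prop:known}
The stationary energy solution $u^\eps$ of \eqref{SBE} is unique in law. As $\eps\to0$, the finite-dimensional distributions of $u^\eps_s(\varphi)$, $s\ge0$, $\varphi\in C_c^\infty(\R)$, converge to those of $\partial_x\fh(s,\cdot)(\varphi)$.
\end{proposition}

Indeed, \cite[Theorem 2.4]{GP} identifies $u^\eps$ with the derivative of the Cole-Hopf solution of \eqref{KPZ} started from Brownian motion. By \cite[Theorem 1.8]{Wu}, in which $\eps=2^{-5/3}T^{-1/3}$, the Cole-Hopf solution started from a continuous $f$ of at most linear growth converges in law to $\fh(\cdot,\cdot;f)$, locally uniformly on $(0,\infty)\times\R$, up to a deterministic function of time. We apply this conditionally on the Brownian motion.

\subsection{Model and result}
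By a \emph{rate} we mean a nondecreasing function $g:\Z_+\to[0,\infty)$ with $g(0)=0<g(1)$. In the totally asymmetric zero-range process $\eta(t)\in\Z_+^\Z$, a particle jumps from $j$ to $j+1$ at rate $g(\eta_j)$. For $0<\alpha<\sup g$, the product measure with marginal
\[
\nu(k)=\frac1{Z(\alpha)}\frac{\alpha^k}{g(1)\cdots g(k)}
\]
is invariant. Its density $R(\alpha)=\alpha Z'(\alpha)/Z(\alpha)$ increases from $0$ to $\infty$, and the flux is the inverse function $\Phi=R^{-1}$. We write $\nu_\rho$ for the product measure of density $\rho$. The stationary process exists for every rate and for all $t\in\R$; we recall its construction in Section \ref{sec:outline}.

The height function $h(t,j)$ satisfies $h(0,0)=0$ and $h(t,j-1)-h(t,j)=\eta_j(t)$, and it increases by one when a particle jumps from $j$ to $j+1$. We center it by setting $\bar h(t,j)=h(t,j)-\Phi(\rho)t+\rho j$.

Fix $\rho>0$. The scaling parameter $n$ tends to infinity along any sequence of real numbers, and $g_n$ is a rate with flux $\Phi_n$.

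\begin{assumption}\label{ass}
The rates $g_n$ converge pointwise to a rate $g_\infty$. Moreover, $\sqrt n\,|\Phi_n''(\rho)|\to\infty$ and $\Phi_n'''(\rho)=O(|\Phi_n''(\rho)|)$.
\end{assumption}

For a fixed rate this says only that $\Phi''(\rho)\ne0$. That condition holds at every density if $g$ is concave and not linear \cite[Appendix]{BKS}. Let $\chi_n=\Var_{\nu_\rho}[\eta_0]$ and
\[
v_n=\Phi_n'(\rho),\qquad T_n=\frac{n^{3/2}}{\sqrt{2\chi_n}\,|\Phi_n''(\rho)|},\qquad a_n=\sgn(\Phi_n''(\rho))\sqrt{\frac2{\chi_nn}} .
\]
The rescaled height function of the process with rate $g_n$ is
\[
\fh^n(t,x)=a_n\bar h\big(tT_n,\lfloor v_ntT_n+nx\rfloor\big).
\]

\begin{theorem}\label{thm:main}
Suppose that Assumption \ref{ass} holds and that the process starts from $\nu_\rho$. For all $t_1,\dots,t_k\ge0$, the functions $\fh^n(t_i,\cdot)$ converge jointly in distribution to $\fh(t_i,\cdot)$, in the locally uniform topology. Moreover, $\fh^n(t,x)^2$ is uniformly integrable in $n$ for each $(t,x)$.
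\end{theorem}

By summation by parts, the density fluctuation field
\[
a_n\sum_{j\in\Z}(\eta_j(tT_n)-\rho)\,\varphi\Big(\frac{j-v_ntT_n}n\Big)
\]
then converges to $-\partial_x\fh(t,\cdot)(\varphi)$ in the sense of finite-dimensional distributions. Taking $g_n=g$ and $T_n=t$ gives the following.

\begin{corollary}
Let $g$ be any rate with $\Phi''(\rho)\ne0$, and let $\chi=\Var_{\nu_\rho}[\eta_0]$. Under $\nu_\rho$, as $t\to\infty$,
\[
\sgn(\Phi''(\rho))\,\frac{\bar h(t,\lfloor\Phi'(\rho)t\rfloor)}{\big(\frac12\chi^2|\Phi''(\rho)|\,t\big)^{1/3}}
\]
converges to the Baik-Rains distribution, and its variance converges to the variance of that distribution.
\end{corollary}

For concave rates we can leave equilibrium.

\begin{theorem}\label{thm:noneq}
Suppose that Assumption \ref{ass} holds and that each $g_n$ is concave. Start from deterministic configurations such that $\fh^n(0,\cdot)$ converges locally uniformly to a continuous function $f$, and $|\fh^n(0,x)|\le C_0(1+|x|)$ for all $n$ and $x$. Then the finite-dimensional distributions of $\fh^n$ converge to those of $\fh(\cdot,\cdot;f)$.
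\end{theorem}

For example, if $\eta_j(0)=\lfloor\rho j\rfloor-\lfloor\rho(j-1)\rfloor$, then $f=0$ and $4^{1/3}\fh^n(1,0)$ converges to the GOE Tracy-Widom law \cite{MQR}.

\subsection{Relation to the high-temperature regime and \texorpdfstring{$q$}{q}-TASEP}
As in \cite{Ha}, let $G$ be an increasing $C^4$ function with bounded derivatives and $G(0)=0<G'(0)$. Put $g_n(k)=\beta_n^{-1}G(\beta_nk)$ with $\beta_n\to0$, and let $z=\alpha/G'(0)$. We expand the terms of $Z_n$ with $k\le c/\beta_n$ by Taylor's formula, and bound the others using $g_n(k)\ge c'\min(k,\beta_n^{-1})$. This gives
\[
Z_n(\alpha)=e^z\Big(1-\beta_n\frac{G''(0)}{4G'(0)}(z^2+2z)\Big)+O(\beta_n^2)
\]
uniformly on bounded subsets of $\mathbb C$. Therefore $\Phi_n''(\rho)=\beta_nG''(0)+O(\beta_n^2)$ and $\Phi_n'''(\rho)=O(\beta_n^2)$.

If $G''(0)\neq0$, Assumption \ref{ass} thus holds exactly when $\sqrt n\beta_n\to\infty$. This condition cannot be relaxed, since at $\beta_n=n^{-1/2}$ one has $T_n\asymp n^2$ and the limit is the stochastic Burgers equation \cite{Ha}. The choice $G(x)=1-e^{-x}$ gives the gap process of $q$-TASEP with $q=e^{-\beta_n}$. Both of our theorems apply to it, for fixed $q$ as well as for $q\to1$ with $\sqrt n(1-q)\to\infty$.

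\section{Proof outline}\label{sec:outline}
We drop the index $n$ and put $\alpha=\Phi(\rho)$. By Assumption \ref{ass} and dominated convergence, there are $c_0>0$ and $k_0$ such that, for large $n$,
\begin{equation}\label{adm}
c_0\le\alpha\le c_0^{-1},\qquad c_0\le g(1)\le c_0^{-1},\qquad g(k_0)\ge(1+c_0)\alpha .
\end{equation}
The same holds for all densities near $\rho$. Under \eqref{adm}, the law $\nu$ has uniformly geometric tails and $\chi$ is bounded above and below. Also $R$ is analytic and bounded on a complex neighborhood of $\alpha$ of fixed size. We set
\[
m=R'(\alpha)=\chi/\alpha=1/v,\qquad\kappa=R''(\alpha)=-\Phi''(\rho)/v^3,\qquad\bar\kappa=|R''(\alpha)|+|R'''(\alpha)| .
\]

We first exchange the roles of space and time. Let $\Omega$ be the space of locally finite counting measures on the time axis $\R$. Let $\bP$ be the Poisson law of intensity $\alpha$ on $\Omega$, with expectation $\bE$. Take $A\in\Omega$ and an independent Poisson process $\Pi$ of unit intensity on $\R\times(0,\infty)$. The \emph{queue} $\zeta$ with input $A$ increases by one at each point of $A$, and decreases by one at time $t$ if $\Pi$ has a point $(t,z)$ with $z\le g(\zeta_{t-})$. We start it empty at time $-s$ and take the monotone limit as $s\to\infty$. Its output $A'$ is the set of times at which it decreases.

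If $A\sim\bP$, then $\zeta$ is a stationary birth and death chain with marginal $\nu$, and so it is reversible. This gives Burke's theorem:
\begin{equation}\label{Burke}
\text{the reflection $t\mapsto-t$ preserves the law of $\zeta$ and exchanges $A$ and $A'$.}
\end{equation}
In particular $A'\sim\bP$, and $\zeta_t$ is independent of the part of $A'$ before time $t$. Feeding the output of each site into the next one gives consistent processes on half-lines, and hence the stationary zero-range process on $\Z$; see \cite[Chapter 2]{Ke}.

Let $K$ be the Markov kernel that sends $A$ to $A'$ translated by $-m$. Let $\xi_j$ be the point process of jump times from $j$ to $j+1$, translated by $-jm$. Then $(\xi_j)_{j\in\Z}$ is a stationary Markov chain with kernel $K$.

Next we add viscosity. Let $B_s$ be the kernel that moves all points independently by centered Gaussian variables of variance $2s$. It is a self-adjoint semigroup on $L^2(\bP)$. For $\gamma\ge0$, the \emph{viscous chain} has kernel
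\[
P_\gamma=B_{\gamma/2}KB_{\gamma/2}.
\]
We denote it again by $(\xi_j)$, and write $\E_\gamma$ for its stationary expectation. The zero-range process is the case $\gamma=0$.

The natural scales for the index $j$ and for the time axis are $N=vT$ and $w=n/v$. By the definitions and Assumption \ref{ass},
\begin{equation}\label{scales}
\alpha a^2w=2,\qquad\frac{N\kappa}{aw^2}=-\frac12,\qquad\bar\kappa N\asymp n^{3/2},\qquad n\ll N\ll n^2 .
\end{equation}
We write $\langle\omega,\varphi\rangle=\int\varphi\,d\omega$, $\bar\omega=\omega-\alpha\,dt$ and
\[
\cY_j(\varphi)=a\langle\bar\xi_j,\varphi(\cdot/w)\rangle .
\]
The proof of Theorem \ref{thm:main} rests on three propositions.

\begin{proposition}\label{prop:visc}
For integers $0\le j_0\le\dots\le j_k$ and $\varphi_0,\dots,\varphi_k\in\cS(\R)$,
\[
\Big|\E_\gamma e^{i\sum_l\cY_{j_l}(\varphi_l)}-\E_0e^{i\sum_l\cY_{j_l}(\varphi_l)}\Big|
\le\frac{2\sqrt{2kj_k\gamma}}w\Big(\sum_l\|\varphi_l'\|_{L^1}\Big)\Big(\sum_l\|\varphi_l\|_\infty\Big).
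\]
\end{proposition}

\begin{proposition}\label{prop:weak}
Fix $\eps>0$ and let $\gamma=\eps w^2/N$. If $j_l\ge0$ and $j_l/N\to s_l$, then $(\cY_{j_l}(\varphi_l))_{l\le k}$ converges in distribution under $\E_\gamma$ to $(u^\eps_{s_l}(\varphi_l))_{l\le k}$.
\end{proposition}

For this value of $\gamma$, the bound in Proposition \ref{prop:visc} is $O(\sqrt\eps)$ uniformly in $n$. So we may let $n\to\infty$ and then $\eps\to0$, and Proposition \ref{prop:known} identifies the limit of $\cY$ at $\gamma=0$. The third proposition allows us to pass from $\cY$ to the height itself.

\begin{proposition}\label{prop:second}
Add a second class particle at time $0$ to the stationary zero-range process, and let $Mm+\tau_M$ be the time it needs to pass $M\ge1$ sites. With $C$ depending only on $c_0$ and $k_0$,
\[
\E_0[\tau_M^2]\le C\big(M+(\bar\kappa M)^{4/3}\big),\qquad
\E_0\big[\langle\xi_M-\xi_0,\varphi\rangle^2\big]\le C\big(M+(\bar\kappa M)^{4/3}\big)\|\varphi'\|^2 .
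\]
\end{proposition}

The three propositions are proved in Sections \ref{sec:visc}, \ref{sec:weak} and \ref{sec:main}, respectively.

\section{The vanishing viscosity estimate}\label{sec:visc}

\subsection{Preliminaries}
Let $D_tF(\omega)=F(\omega+\delta_t)-F(\omega)$. We use the chaos expansion of $F\in L^2(\bP)$, see \cite[Chapter 18]{LP}:
\[
F=\sum_kI_k(f_k),\qquad f_k(u)=\frac1{k!}\bE[D_u^kF],\qquad\bE[|I_k(f_k)|^2]=k!\,\alpha^k\|f_k\|_{L^2}^2 .
\]
Here $D_u^k=D_{u_1}\cdots D_{u_k}$. We have $D_tI_k(f_k)=kI_{k-1}(f_k(t,\cdot))$ and $B_sI_k(f_k)=I_k(e^{s\Delta}f_k)$.

Suppose that a point $t$ is added to the input of the queue, and that $\Pi$ is unchanged. The queue becomes $\zeta+\mathbf 1_{[t,e(t))}$, where $e(t)$ is the time of the first point $(r,z)$ of $\Pi$ with $r>t$ and $g(\zeta_{r-})<z\le g(\zeta_{r-}+1)$. The path $\zeta$ carries no information on these points. Hence
\begin{equation}\label{exit}
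\mathbb P\big(e(t)>t'\mid\zeta\big)=\exp\Big(-\int_t^{t'}c(r)dr\Big),\qquad c(r)=g(\zeta_r+1)-g(\zeta_r)\ge0 .
\end{equation}
The integral of $c$ diverges at both ends of $\R$, because $c=g(1)$ when the queue is empty. The extra point is a second class particle.

Define two Markov kernels on $\R\times\Omega$. The kernel $\hat K$ sends $(t,A)$ to $(e(t),A')$ translated by $-m$. The kernel $\hat B_s$ moves the marked point $t$ and the points of $\omega$ independently, by Gaussian variables of variance $2s$. By construction,
\begin{equation}\label{commute}
D(KF)=\hat K(DF),\qquad D(B_sF)=\hat B_s(DF).
\end{equation}
Let $(\tau_j,\xi_j)$ be the chain with kernel $\hat B_{\gamma/2}\hat K\hat B_{\gamma/2}$, and let $\E_\gamma^{t,\omega}$ be its expectation from $(t,\omega)$. For $\gamma=0$, $t=0$ and $\omega\sim\bP$, this is the variable $\tau_j$ of Proposition \ref{prop:second}.

Let $\mathscr G$ be the class of $G\in L^2(\bP)$ such that $DG$ is bounded and
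\[
D_tG=\int_{-\infty}^tG'(r,\cdot)\,dr\qquad\text{for some }G'\in L^1(dr\otimes\bP).
\]
For $G\in\mathscr G$, let $\mu_G$ be the complex measure with density $G'$ with respect to $dr\otimes\bP$, and let $\|\mu_G\|$ be its total variation. We write $K^*$ for the transpose of $K$ in $L^2(\bP)$.

By \eqref{commute}, $DF$ evolves backward with the second class particle. The next lemma shows that $\mu_G$ evolves forward with the \emph{same} particle. A related description of the second class particle by the gradient of the mean density appears in \cite{BN}.

\begin{lemma}\label{lem:inter}
If $G\in\mathscr G$, then $K^*G$ and $B_sG$ belong to $\mathscr G$, and
\[
\mu_{K^*G}=\mu_G\hat K,\qquad\mu_{B_sG}=\mu_G\hat B_s .
\]
\end{lemma}
\begin{proof}
The kernel $\hat B_s$ commutes with translations of the marked point and is symmetric with respect to $dt\otimes\bP$. Together with \eqref{commute}, this proves the claim for $B_s$.

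For $K$ we may ignore the translation by $-m$, so that $K^*G(A')=\bE[G(A)\mid A']$. By \eqref{Burke}, $A$ is the output of a queue that runs backward in time with input $A'$. Apply \eqref{exit} to this queue. Adding a point $t'$ to $A'$ adds to $A$ a point $t<t'$, whose density given $\zeta$ is $c(t)\exp(-\int_t^{t'}c)$. Hence $DK^*G$ is bounded, and by Fubini's theorem
\begin{align*}
D_{t'}K^*G(A')&=\bE\Big[\int_{-\infty}^{t'}c(t)e^{-\int_t^{t'}c}\,D_tG(A)\,dt\Bigm|A'\Big]\\
&=\bE\Big[\int_{-\infty}^{t'}G'(r,A)\big(1-e^{-\int_r^{t'}c}\big)dr\Bigm|A'\Big]
=\bE\Big[\int G'(r,A)\mathbf 1_{\{e(r)\le t'\}}dr\Bigm|A'\Big].
\end{align*}
The last equality is \eqref{exit} for the forward queue. Since $e(r)$ has a density given $\zeta$, the measure $\mu_G\hat K$ has a density with respect to $dt\otimes\bP$. The last expression is the integral of that density over $(-\infty,t']$.
\end{proof}

\begin{lemma}\label{lem:onestep}
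Let $G\in\mathscr G$, and let $F\in L^2(\bP)$ have $DF$ bounded. For $s>0$,
\[
\frac d{ds}\bE[G\,B_sF]=-\frac\alpha{2s}\int\E\big[W_s\,D_{t+W_s}F(\omega_s)\big]\,\mu_G(dt,d\omega),
\]
where $(t+W_s,\omega_s)$ has the law $\hat B_s((t,\omega),\cdot)$.
\end{lemma}
\begin{proof}
Let $g_k$ and $f_k$ be the chaos kernels of $G$ and $F$. Since they are symmetric,
\begin{align*}
\frac d{ds}\bE[G\,B_sF]&=-\sum_kk!\,\alpha^kk\int_{\R^k}\partial_1e^{s\Delta/2}g_k\;\partial_1e^{s\Delta/2}f_k\\
&=-\alpha\int\bE\big[\partial_tD_tB_{s/2}G\;\partial_tD_tB_{s/2}F\big]dt .
\end{align*}
By Lemma \ref{lem:inter}, the first factor is the density of $\mu_G\hat B_{s/2}$. By \eqref{commute}, the second factor is the bounded function $\partial_t\hat B_{s/2}DF$. The derivative therefore equals $-\alpha\int\partial_t\hat B_sDF\,d\mu_G$. Differentiating the Gaussian density gives
\[
\partial_t\hat B_sDF(t,\omega)=(2s)^{-1}\E[W_sD_{t+W_s}F(\omega_s)].\qedhere
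\]
\end{proof}

\begin{theorem}\label{thm:formula}
Let $G$ and $F$ be as in Lemma \ref{lem:onestep}, and let $M\ge1$. The function $\gamma\mapsto\bE[G\,P_\gamma^MF]$ is continuous on $[0,\infty)$, and for $\gamma>0$,
\begin{equation}\label{formula}
\frac d{d\gamma}\bE[G\,P_\gamma^MF]=-\frac\alpha{2\gamma}\int\E_\gamma^{t,\omega}\big[W\,D_{\tau_M}F(\xi_M)\big]\,\mu_G(dt,d\omega).
\end{equation}
Here $W$ is the sum of the $2M$ Gaussian displacements of the marked point, and has variance $2M\gamma$. In particular,
\begin{equation}\label{derbound}
\Big|\frac d{d\gamma}\bE[G\,P_\gamma^MF]\Big|\le\alpha\sqrt{\frac M{2\gamma}}\;\|\mu_G\|\,\|DF\|_\infty .
\end{equation}
\end{theorem}
\begin{proof}
The semigroup $B_s$ is strongly continuous, and it is differentiable in norm for $s>0$. So we may differentiate the $2M$ factors $B_{\gamma/2}$ in $P_\gamma^M$ one at a time. Consider the $l$-th factor.

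The operators to its left act on $G$ by transposition. By Lemma \ref{lem:inter}, they transport $\mu_G$ along the marked chain up to this factor. The operators to its right act on $F$. By \eqref{commute}, they replace $DF$ by the conditional expectation of $D_{\tau_M}F(\xi_M)$ given the state just after this factor. Lemma \ref{lem:onestep} with $s=\gamma/2$, together with $ds/d\gamma=1/2$, now shows that the $l$-th factor contributes the right-hand side of \eqref{formula} with $W$ replaced by the $l$-th displacement. Summing over $l$ gives \eqref{formula}. Then \eqref{derbound} follows from $\E|W|\le\sqrt{2M\gamma}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:visc}}
Put $F_l(\omega)=\exp(ia\langle\bar\omega,\varphi_l(\cdot/w)\rangle)$. Since $D_tF_l=F_l\,(e^{ia\varphi_l(t/w)}-1)$, we have $F_l\in\mathscr G$ and
\[
\|\mu_{F_l}\|\le|a|\,\|\varphi_l'\|_{L^1},\qquad\|DF_l\|_\infty\le|a|\,\|\varphi_l\|_\infty .
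\]
Both $\|\mu_G\|$ and $\|DG\|_\infty$ are subadditive under products of functions bounded by one. For $\|\mu_G\|$, this follows by differentiating $G_1(\omega+\delta_t)G_2(\omega+\delta_t)$ in $t$. Moreover, $P_\gamma^*$ does not increase $\|\mu_G\|$ by Lemma \ref{lem:inter}, and $P_\gamma$ does not increase $\|DF\|_\infty$ by \eqref{commute}.

Now differentiate $\E_\gamma[\prod_lF_l(\xi_{j_l})]$ in $\gamma$. To the steps between $j_{l-1}$ and $j_l$ we apply \eqref{derbound}, with
\[
G=\E_\gamma\Big[\prod_{p<l}F_p(\xi_{j_p})\Bigm|\xi_{j_{l-1}}\Big],\qquad
F=\E_\gamma\Big[\prod_{p\ge l}F_p(\xi_{j_p})\Bigm|\xi_{j_l}\Big].
\]
Since $\sum_l\sqrt{j_l-j_{l-1}}\le\sqrt{kj_k}$, the total derivative is bounded by
\[
\alpha a^2\sqrt{\frac{kj_k}{2\gamma}}\Big(\sum_l\|\varphi_l'\|_{L^1}\Big)\Big(\sum_l\|\varphi_l\|_\infty\Big).
\]
Integrating in $\gamma$ and using $\alpha a^2=2/w$ completes the proof.\qed

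\section{The second-order Boltzmann-Gibbs principle}\label{sec:BG}
In this section constants depend only on $c_0$, $k_0$ and $\iota$. For one queue with input $A\sim\bP$, define its current and, for $\psi\in\cS(\R)$, the averaged current by
\[
J_t=\zeta_{t+m}-A((t,t+m]),\qquad V(\psi)=\int\psi(t)(J_t-\bE J_0)\,dt .
\]
Since $d\zeta=A-A'$, one step of $K$ changes $\langle A,\varphi\rangle$ by exactly $V(\varphi')$.

We extend the viscous chain to a real index $r\ge0$. The points perform independent Brownian motions with generator $\gamma\,d^2/dt^2$, and $K$ acts at each $r=j+\frac12$. Let $V_j$ be the functional $V$ for the queue used at $j+\frac12$. By It\^o's formula,
\begin{equation}\label{Ito}
\langle\xi_r-\xi_0,\varphi\rangle=\gamma\int_0^r\langle\bar\xi_{r'},\varphi''\rangle dr'+\mathcal M_r(\varphi)+\sum_{j+1/2\le r}V_j(\varphi').
\end{equation}
Here $\mathcal M(\varphi)$ is a continuous martingale with quadratic variation $2\gamma\int_0^r\langle\xi_{r'},(\varphi')^2\rangle dr'$.

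Following the scheme of \cite{GJ}, we replace the current by a quadratic functional. For $\ell\ge1$ put
\[
\cQ_\ell(\psi)=\frac\kappa2\int\psi(t)\,I_2\big(\iota_\ell(\cdot-t)^{\otimes2}\big)dt .
\]

\begin{theorem}[Second-order Boltzmann-Gibbs principle]\label{thm:BG}
For $\gamma,M,\ell\ge1$,
\begin{gather}
\E_\gamma\Big[\max_{k\le M}\Big|\sum_{j<k}\big\{V_j(\psi)-B_{\gamma/2}\cQ_\ell(\psi)(\xi_j)\big\}\Big|^2\Big]
\le CM\Big(1+\frac{\kappa^2\ell+\bar\kappa^2\log(2M\gamma)}\gamma\Big)\|\psi\|^2,\label{BG1}\\
\E_\gamma\Big[\Big|\sum_{j<M}B_{\gamma/2}\cQ_\ell(\psi)(\xi_j)\Big|^2\Big]\le C\kappa^2M^{3/2}\gamma^{-1/2}\|\psi\|^2 .\label{BG2}
\end{gather}
\end{theorem}

\subsection{Preliminaries}
Let $f(A)=\bE[J_0\mid A]$ and $U(\psi)=\bE[V(\psi)\mid A]$.

\begin{lemma}\label{lem:local}
We have $\bE[V(\psi)^2]\le C\|\psi\|^2$, and $\|D_u^kf\|_{L^2(\bP)}\le Ce^{-|u|/C}$ for $1\le k\le4$. The integral $\int_{\R^k}\bE[D_u^kf]\,du$ equals $0$, $R''(\alpha)$ and $R'''(\alpha)$ for $k=1,2,3$, respectively.
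\end{lemma}
\begin{proof}
By \eqref{adm}, the queue has a uniformly negative drift above $k_0$, and its death rate is bounded below when it is nonempty. So the time to empty, starting from the stationary value plus $4$, has a uniformly exponential tail.

If the stationary queue empties during $[t/2,t]$, it agrees at time $t$ with the queue started empty at $t/2$. Hence $|\mathrm{Cov}(J_0,J_t)|\le Ce^{-|t|/C}$, which gives the first bound.

For the second bound, drive by the same $\Pi$ the $2^k$ queues obtained by adding subsets of $\{u_1,\dots,u_k\}$ to $A$. The difference $D_u^kJ_0$ is bounded, and it vanishes if some $u_i>m$. Suppose that $u_1=\min_iu_i<0$. If the largest of the $2^k$ queues empties during $[u_1,0]$, then they all do. From that time on the point $u_1$ has no effect, so $D_u^kJ_0=0$. The interval $[u_1,0]$ contains a subinterval of length $|u_1|/k$ with no added point in its interior. So the largest queue fails to empty with probability at most $Ce^{-|u_1|/C}$. This proves the second bound.

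Under a Poisson input of intensity $\lambda$, the mean of $J_0$ is $R(\lambda)-m\lambda$. By the Margulis-Russo formula \cite[Chapter 19]{LP}, its $k$-th derivative at $\alpha$ is $\int\bE[D_u^kf]du$. More precisely, we apply that formula to the queue started empty at time $-s$ and let $s\to\infty$. This is allowed because the preceding bounds are uniform in $s$ and in $\lambda$ near $\alpha$. Since $m=R'(\alpha)$, the last claim follows.
\end{proof}

For a centered $H\in L^2(\bP)$ and $0<\lambda\le1$, set
\[
\|H\|_{-1,\lambda}^2=\int_0^\infty e^{-\lambda s}\bE[H\,B_sH]\,ds .
\]

\begin{lemma}\label{lem:res}
For $\ell\ge1$,
\begin{gather*}
\|\cQ_\ell(\psi)\|_{-1,\lambda}^2\le C\kappa^2\lambda^{-1/2}\|\psi\|^2,\\
\|U(\psi)-\cQ_\ell(\psi)\|_{-1,\lambda}^2\le C\big(1+\kappa^2\ell+\bar\kappa^2\log(2/\lambda)\big)\|\psi\|^2 .
\end{gather*}
\end{lemma}
\begin{proof}
Let $f_k$ be the chaos kernels of $f$. The $k$-th kernel of $U(\psi)$ has Fourier transform $\hat\psi(z_1+\dots+z_k)\hat f_k(z)$. Its contribution to the squared norm is
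\begin{equation}\label{Fourier}
\frac{k!\,\alpha^k}{(2\pi)^k}\int_{\R^k}\frac{|\hat\psi(z_1+\dots+z_k)|^2\,|\hat f_k(z)|^2}{\lambda+|z|^2}\,dz .
\end{equation}
For $\cQ_\ell(\psi)$, we take $k=2$ and replace $\hat f_2(z)$ by $\frac\kappa2\hat\iota(\ell z_1)\hat\iota(\ell z_2)$. The first bound then follows from $\int(\lambda+z_1^2)^{-1}dz_1=\pi\lambda^{-1/2}$.

We prove the second bound chaos by chaos. By Lemma \ref{lem:local}, for $k\le3$,
\[
|\hat f_k(z)-\hat f_k(0)|\le C(1\wedge|z|),\qquad\hat f_1(0)=0,\quad\hat f_2(0)=\kappa/2,\quad|\hat f_3(0)|\le\bar\kappa .
\]
So the first chaos contributes at most $C\|\psi\|^2$. For the second chaos,
\[
\big|\hat f_2(z)-\tfrac\kappa2\hat\iota(\ell z_1)\hat\iota(\ell z_2)\big|\le C(1\wedge|z|)+C|\kappa|(1\wedge\ell|z|).
\]
Integrating first along the lines on which $z_1+z_2$ is constant, we obtain $C(1+\kappa^2\ell)\|\psi\|^2$. For the third chaos, the region $|z|>1$ in \eqref{Fourier} contributes at most $\bE[V(\psi)^2]\le C\|\psi\|^2$. The region $|z|\le1$ contributes at most
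\[
C\|\psi\|^2\int_{[-1,1]^2}\Big(1+\frac{\bar\kappa^2}{\lambda+z_1^2+z_2^2}\Big)dz_1dz_2\le C\big(1+\bar\kappa^2\log(2/\lambda)\big)\|\psi\|^2 .
\]

Finally, let $H$ be the projection of $U(\psi)$ on the chaoses of order at least four. By the chaos expansion, $\bE[(B_sH)^2]\le C\int\bE[(D_u^4B_sU(\psi))^2]du$. Let $p_s$ be the Gaussian density of variance $2s$. By \eqref{commute}, translation invariance and Minkowski's inequality,
\[
\|D_u^4B_sU(\psi)\|_{L^2(\bP)}\le\int_{\R^4}\|D_y^4f\|_{L^2(\bP)}\int_\R|\psi(t)|\prod_{i=1}^4p_s(u_i-y_i-t)\,dt\,dy .
\]
Take the $L^2(du)$ norm and use Lemma \ref{lem:local}. This gives
\[
\bE[(B_sH)^2]\le C\iint|\psi(t)\psi(t')|\,p_{2s}(t-t')^4\,dt\,dt'\le Cs^{-3/2}\|\psi\|^2 .
\]
Also $\bE[(B_sH)^2]\le C\|\psi\|^2$ for all $s$. Integrating in $s$, we get $\|H\|_{-1,\lambda}^2\le C\|\psi\|^2$.
\end{proof}

The next lemma is a discrete-time form of the Kipnis-Varadhan inequality \cite{KV}.

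\begin{lemma}\label{lem:KV}
For a centered $H\in L^2(\bP)$ and $M,\gamma\ge1$,
\[
\E_\gamma\Big[\max_{k\le M}\Big|\sum_{j<k}B_{\gamma/2}H(\xi_j)\Big|^2\Big]\le C\frac M\gamma\|H\|_{-1,1/(M\gamma)}^2 .
\]
\end{lemma}
\begin{proof}
Write $P=P_\gamma$ and $P^s=(P+P^*)/2$. Since $K$ is a contraction, $P^s\le B_\gamma$ as quadratic forms. Let $Y=B_{\gamma/2}H$ and $F=(M^{-1}+1-P^s)^{-1}Y$. Then
\[
M^{-1}\bE[F^2]+\bE[F(1-P^s)F]=\bE[FY]\le\bE\big[Y(M^{-1}+1-B_\gamma)^{-1}Y\big]\le\gamma^{-1}\|H\|_{-1,1/(M\gamma)}^2 .
\]
The last step uses the spectral theorem and $e^{-x}/(M^{-1}+1-e^{-x})\le(M^{-1}+x)^{-1}$ for $x\ge0$.

The variables $d_j=F(\xi_{j+1})-PF(\xi_j)$ and $d_j^*=F(\xi_j)-P^*F(\xi_{j+1})$ are forward and backward martingale differences. With $F^*=(1-P^*)F$, we have
\[
\sum_{j<k}Y(\xi_j)=\frac1M\sum_{j<k}F(\xi_j)+\frac12\sum_{j<k}(d_j+d_j^*)+\frac12\big(F^*(\xi_0)-F^*(\xi_k)\big).
\]
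Each of $d_j$, $d_j^*$ and $F^*(\xi_j)$ has second moment at most
\[
\E_\gamma[(F(\xi_1)-F(\xi_0))^2]=2\bE[F(1-P^s)F].
\]
By Doob's inequality, the expectation in the lemma is at most $CM\bE[FY]$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:BG}}
The variables $V_j(\psi)-B_{\gamma/2}U(\psi)(\xi_j)$ are martingale differences. By Lemma \ref{lem:local}, their variances are at most $C\|\psi\|^2$. By Doob's inequality, they contribute at most $CM\|\psi\|^2$ to \eqref{BG1}. It remains to apply Lemma \ref{lem:KV} to $H=U(\psi)-\cQ_\ell(\psi)$ and to use Lemma \ref{lem:res}. The same two lemmas with $H=\cQ_\ell(\psi)$ give \eqref{BG2}.\qed

\section{Convergence of the viscous chain}\label{sec:weak}
We now prove Proposition \ref{prop:weak}. Here $\gamma=\eps w^2/N$, which tends to infinity by \eqref{scales}. Constants may depend on $\eps$, on the test function $\varphi$ and on a time horizon $S$. Put $\cY_s^n=\cY_{sN}$ and $\psi=(\varphi(\cdot/w))'$, so that $a^2\|\psi\|^2\le Cn^{-2}$. By \eqref{Ito},
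\begin{equation}\label{decomp}
\cY_s^n(\varphi)=\cY_0^n(\varphi)+\eps\int_0^s\cY_r^n(\varphi'')dr+\mathcal M_s^n(\varphi)+\cB_s^n(\varphi),
\end{equation}
where $\mathcal M^n(\varphi)$ is a continuous martingale and $\cB_s^n(\varphi)=a\sum_{j+1/2\le sN}V_j(\psi)$.

\subsection{Tightness}
Each $\xi_r$ has law $\bP$, and $\alpha a^2w=2$. So $\cY_s^n$ converges to a white noise of variance $2$ for each $s$. For the same reason, the quadratic variation of $\mathcal M^n(\varphi)$ converges in $L^2$ to $4\eps\|\varphi'\|^2s$. Hence this martingale converges to a Brownian motion. The increments of the integral in \eqref{decomp} have second moment at most $C|s-s'|^2$.

For the last term, let $\tilde\cB^{n,\ell}_s$ be the linear interpolation of $a\sum_{j<sN}B_{\gamma/2}\cQ_\ell(\psi)(\xi_j)$ between the points $s\in N^{-1}\Z_+$. By \eqref{scales},
\[
Nn^{-2}\to0,\qquad N\bar\kappa^2\gamma^{-1}\le Cn,\qquad\kappa^2N^{3/2}\gamma^{-1/2}\le Cn^2 .
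\]
Theorem \ref{thm:BG} therefore gives
\begin{equation}\label{Bbounds}
\E_\gamma\Big[\sup_{s\le S}\big|\cB_s^n(\varphi)-\tilde\cB_s^{n,\ell}\big|^2\Big]\le\frac{C\ell}n+o(1),\qquad
\E_\gamma\Big[\big|\tilde\cB_s^{n,\ell}-\tilde\cB_{s'}^{n,\ell}\big|^2\Big]\le C|s-s'|^{3/2}.
\end{equation}
The interpolation error is included in $o(1)$, since by \eqref{BG2} with $M=1$ its second moment is at most $CNn^{-2}$.

Take $\ell=1$. The criteria of Kolmogorov and Mitoma \cite{Mi} show that $(\cY^n,\mathcal M^n,\cB^n)$ is tight in the Skorohod space of $\cS'(\R)$-valued paths, and that all limit points are continuous.

\subsection{Identification of the limit point}
Let $(u,\mathcal M,\cB)$ be a limit point. We have already checked (1) of Definition \ref{def:energy}. Since $\mathcal M^n(\varphi)$ is bounded in $L^2$, the martingale property passes to the limit in \eqref{decomp}, and this gives (3). By \eqref{Bbounds}, the process $\cB(\varphi)$ has zero quadratic variation.

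To identify $\cB$, take $\ell=\delta w$ with $\delta>0$ fixed. The operator $B_{\gamma/2}$ replaces $\iota_\ell$ in $\cQ_\ell$ by $e^{\gamma\Delta/2}\iota_\ell$. This has a vanishing effect, because $\gamma/w^2\to0$. We also have
\[
I_2(\phi^{\otimes2})=\langle\bar\omega,\phi\rangle^2-\langle\bar\omega,\phi^2\rangle-\alpha\|\phi\|^2 .
\]
The constant is removed by $\int\psi=0$, and after rescaling the linear term carries an extra factor $a\to0$. Using \eqref{scales}, we obtain
\[
aN\,B_{\gamma/2}\cQ_{\delta w}(\psi)(\xi_j)=\frac{N\kappa}{2aw^2}\Theta_\delta(\cY_j;\varphi)+o(1)=-\frac14\Theta_\delta(\cY_j;\varphi)+o(1)
\]
in $L^1$, uniformly in $j$. Hence $\tilde\cB_s^{n,\delta w}$ converges to $-\frac14\int_0^s\Theta_\delta(u_r;\varphi)dr$, jointly with the other terms. By \eqref{Bbounds} and Fatou's lemma,
\[
\E\Big[\Big|\cB_s(\varphi)+\frac14\int_0^s\Theta_\delta(u_r;\varphi)dr\Big|^2\Big]\le C\delta .
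\]
This proves (2).

Finally, by \eqref{Burke}, the law of the viscous chain is invariant under reversing the index and reflecting $t\mapsto-t$. So $(u_{S-s}(-\,\cdot))_{s\le S}$ has the same law as $(u_s)_{s\le S}$. The reflection changes the sign of the functional in (2), and therefore (4) follows from (3). Thus $u$ is the stationary energy solution of \eqref{SBE}, which is unique in law. Since $u$ is continuous, Proposition \ref{prop:weak} follows.\qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\subsection{Proof of Proposition \ref{prop:second}}
Start the marked chain from $\tau_0=0$ and $\xi_0\sim\bP$. Put $F(\omega)=\langle\bar\omega,\varphi\rangle$ and $\cV_\gamma(\varphi)=\E_\gamma[\langle\xi_M-\xi_0,\varphi\rangle^2]$. By the chaos expansion, \eqref{commute} and translation invariance,
\[
\bE[F\,P_\gamma^MF]=\alpha\int\varphi(t)\,\E_\gamma[\varphi(t+\tau_M)]\,dt .
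\]
Therefore
\begin{equation}\label{Vtau}
\cV_\gamma(\varphi)=\alpha\,\E_\gamma\big[\|\varphi(\cdot+\tau_M)-\varphi\|^2\big].
\end{equation}
We apply \eqref{formula} with $G=F$, for which $\mu_G=\varphi'(t)dt\otimes\bP$. Since $W$ is centered,
\[
\Big|\frac d{d\gamma}\cV_\gamma(\varphi)\Big|=\frac\alpha\gamma\Big|\int\varphi'(t)\,\E_\gamma\big[W\{\varphi(t+\tau_M)-\varphi(t)\}\big]dt\Big|
\le\sqrt{\frac{2\alpha M}\gamma}\,\|\varphi'\|\,\cV_\gamma(\varphi)^{1/2}.
\]
Hence $\cV_0(\varphi)^{1/2}\le\cV_\gamma(\varphi)^{1/2}+\sqrt{2\alpha M\gamma}\,\|\varphi'\|$.

For $\gamma\ge1$, we bound $\cV_\gamma(\varphi)$ by \eqref{Ito} and by Theorem \ref{thm:BG} with $\ell=1$. This yields
\[
\cV_0(\varphi)\le C\big(M\gamma+\bar\kappa^2M^{3/2}\gamma^{-1/2}\big)\|\varphi'\|^2+CM^2\gamma^2\|\varphi''\|^2 .
\]
Choose $\gamma=1+\bar\kappa^{4/3}M^{1/3}$, so that the bracket is at most $2(M+(\bar\kappa M)^{4/3})$. Replace $\varphi$ by $\varphi(\cdot/L)$, multiply by $L$ and let $L\to\infty$. The term with $\varphi''$ disappears, and Fatou's lemma in \eqref{Vtau} gives the bound on $\E_0[\tau_M^2]$. The second bound follows from \eqref{Vtau}, because $\|\varphi(\cdot+\tau)-\varphi\|\le|\tau|\,\|\varphi'\|$.\qed

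\subsection{Convergence of the height function}
From now on $\gamma=0$. Let $j_l/N\to s_l\ge0$. By stationarity we may shift the indices so that they are nonnegative. We combine Propositions \ref{prop:visc}, \ref{prop:weak} and \ref{prop:known}, letting first $n\to\infty$ and then $\eps\to0$. This shows that
\begin{equation}\label{field}
(\cY_{j_l}(\varphi_l))_{l\le k}\ \Longrightarrow\ \big(\partial_x\fh(s_l,\cdot)(\varphi_l)\big)_{l\le k}
\end{equation}
for $\varphi_l\in C_c^\infty(\R)$. On both sides, the $l$-th entry has variance $2\|\varphi_l\|^2$. So \eqref{field} extends to test functions that depend on $n$ and converge in $L^2(\R)$.

Put $\fg_j(y)=a\bar h(jm+wy,j)$. Then $\cY_j=\partial_y\fg_j$ and $\fg_0(0)=0$. Moreover,
\begin{equation}\label{hg}
\fh^n(t,x)=\fg_j(y_n),\qquad j=\lfloor tN+nx\rfloor,\quad y_n=(tN-j)/n .
\end{equation}
Here $y_n\to-x$, and $j/N\to t$ because $n\ll N$. For $L\ge1$ let
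\[
\phi_{y,L}(z)=\int_{-\infty}^z\iota_L-\mathbf 1_{\{z>y\}},\qquad\mathcal R_{j,L}=\int\iota_L(z)\big(\fg_j(z)-\fg_0(z)\big)dz .
\]
The function $\phi_{y,L}$ is bounded and has compact support. Integration by parts gives
\begin{equation}\label{split}
\fg_j(y)=\cY_j(\phi_{y,L})-\cY_0(\phi_{0,L})+\mathcal R_{j,L}.
\end{equation}

We claim that, for $|j|\le SN$,
\begin{equation}\label{rem}
\E_0[\mathcal R_{j,L}^2]\le C/L
\end{equation}
with $C$ independent of $n$. Indeed, $\mathcal R_{j,L}-\mathcal R_{j,L'}=\cY_0(\varphi)-\cY_j(\varphi)$, where $\varphi\in C_c^\infty(\R)$ and $\varphi'=\iota_L-\iota_{L'}$. By Proposition \ref{prop:second} and \eqref{scales}, its second moment is at most $C\|\iota_L-\iota_{L'}\|^2$. On the other hand, $\fg_j(z)-\fg_0(z)$ is $\pm a$ times a sum of $|j|$ centered currents $J$, evaluated at $wz$. So for fixed $n$, Lemma \ref{lem:local} shows that $\mathcal R_{j,L'}\to0$ in $L^2$ as $L'\to\infty$. This proves \eqref{rem}.

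The identity \eqref{split} also holds with $\fh(t,\cdot)$ and $\fh(0,\cdot)$ in place of $\fg_j$ and $\fg_0$. In that case the remainder tends to $\E[\fh(t,0)]=0$ as $L\to\infty$, by the ergodic theorem. Now let $n\to\infty$ in \eqref{split} using \eqref{field}, and then let $L\to\infty$ using \eqref{rem}. By \eqref{hg}, the finite-dimensional distributions of $\fh^n(t,x)$ converge to those of $\fh(t,-x)$, which are those of $\fh(t,x)$.

For fixed $t$, the function $\fh^n(t,\cdot)-\fh^n(t,0)$ is a rescaled random walk with uniformly geometric tails. Donsker's theorem then gives convergence in the locally uniform topology. Finally, for fixed $L$, the first two terms in \eqref{split} have bounded fourth moments. Together with \eqref{rem}, this gives the uniform integrability of $\fh^n(t,x)^2$.\qed

\section{Proof of Theorem \ref{thm:noneq}}
We compare the given initial condition with conditioned stationary ones, as is done in \cite{ACH,DZ}. Concavity is used to control the influence of distant sites.

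A concave rate is Lipschitz. So the process can be constructed from all the configurations considered below \cite{An}, using one Poisson process $\Pi_j$ for each site. This coupling preserves the order of configurations and the order of height functions. A particle added at site $j$ performs a walk $X^j$. Given the other particles, it leaves a site $i$ at rate $g(\eta_i+1)-g(\eta_i)$, as in \eqref{exit}. By concavity, this rate is nonincreasing in $\eta_i$. Hence
\begin{equation}\label{mono}
\text{$X^j$ is stochastically nonincreasing in the initial configuration.}
\end{equation}

\subsection{Displacement of the second class particle}
Fix $t$ and $b$. We claim that, under $\nu_{\rho'}$ with $|\rho'-\rho|\le bn^{-1/2}$,
\begin{equation}\label{walk}
\mathbb P\big(|X^0(tT)-vtT|>Ln\big)\le CL^{-2}\qquad\text{for all }L\ge1 .
\end{equation}
The derivatives of $\Phi$ and $R$ are uniformly bounded near the given density, and $T\ll n^2$. Hence $|\Phi'(\rho')-v|\,T\le Cn$, and the value of $\bar\kappa$ at density $\rho'$ is at most $C\bar\kappa$. The event $\{X^0(tT)\ge M\}$ says that the particle passes $M$ sites by time $tT$. So, for $Ln\le C'T$, the claim follows from Proposition \ref{prop:second} at density $\rho'$ and Chebyshev's inequality. For $Ln>C'T$ with $C'$ large, it follows because $X^0(tT)$ is dominated by a Poisson variable of mean $g(1)tT$.

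\subsection{Conditioned initial laws}
We may assume $C_0\ge1$. Fix $r\ge3$ and $0<\delta<1$, and put $f_\pm(x)=f(x)\pm8C_0(|x|-r/2)_+$. For $r<L\le\infty$, let $\mu_\pm^L$ be the initial law under which the following three parts are independent.
\begin{itemize}
\item On the sites $|j|\le rn$, it is $\nu_\rho$ conditioned on $\sup_{|x|\le r}|\fh^n(0,x)-f_\pm(x)|<\delta$.
\item On the sites $rn<|j|\le Ln$, it is a product measure with density $\rho+2C_0/(|a|n)$ on one side and $\rho-2C_0/(|a|n)$ on the other. The sides are chosen so that $\fh^n(0,\cdot)$ has drift $\pm2C_0\sgn(x)$ there.
\item On the remaining sites, it is $\nu_\rho$.
\end{itemize}
By Donsker's theorem, the conditioning event has a probability that converges to a positive limit. Let $\mathfrak f_\pm^L$ be Brownian motion of variance $2$ with the corresponding conditioning and drift.

Suppose first that $L<\infty$. The density of $\mu_\pm^L$ with respect to $\nu_\rho$ is a normalized indicator function, multiplied by an exponential of the increments of $\fh^n(0,\cdot)$ over $[-L,-r]$ and $[r,L]$. It converges in law, jointly with $\fh^n(0,\cdot)$, to the density of $\mathfrak f_\pm^L$ with respect to Brownian motion. All these densities have mean one, so they are uniformly integrable. Theorem \ref{thm:main} then shows that, under $\mu_\pm^L$,
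\begin{equation}\label{condconv}
\fh^n\Longrightarrow\fh(\cdot,\cdot;\mathfrak f_\pm^L)\quad\text{in finite-dimensional distributions.}
\end{equation}

We next extend \eqref{condconv} to $L=\infty$. Pass from $\mu_\pm^L$ to $\mu_\pm^\infty$ by a monotone coupling, changing first the sites $j<-Ln$ and then the sites $j>Ln$. Each change moves the height in one direction, so it suffices to bound the change of its mean. We interpolate the parameter $\theta=\log\alpha$ of these sites, over an interval of length $O(n^{-1/2})$. For a marginal $\nu$ of density $\rho'$ and a Lipschitz function $H$, summation by parts gives
\[
\frac d{d\theta}E_\nu[H]=E_\nu\big[q(\eta_j)\{H(\eta_j+1)-H(\eta_j)\}\big],\qquad q(i)=\frac1{\nu(i)}\sum_{l>i}(l-\rho')\nu(l).
\]
By \eqref{adm}, $0\le q(i)\le C(1+i)$.

Let $k=\lfloor vtT+nx\rfloor$. A particle added at $j$ changes $h(tT,k)$ by at most one. It does so only if $X^j(tT)>k$ when $j\le0$, and only if $X^j(tT)\le k$ when $j>0$.

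Each interpolating law lies, in the order of configurations, between two other laws. These are obtained by using the density $\rho-2C_0/(|a|n)$, respectively $\rho+2C_0/(|a|n)$, on all sites $|j|>rn$. Each of the two has a density with respect to the corresponding stationary measure which is bounded uniformly in $n$, because the conditioning determines the number of particles in $[-rn,rn]$ up to $O(\sqrt n)$. By \eqref{mono} and \eqref{walk}, the added particle therefore changes $h(tT,k)$ with probability at most $Cn^2/j^2$, provided that $|j|>Ln$ and $L\ge2|x|+4$.

By H\"older's inequality, the total change of $\fh^n(t,x)$ has $L^1$ norm at most
\[
C|a|\,n^{-1/2}\sum_{|j|>Ln}\Big(\frac{n^2}{j^2}\Big)^{3/4}\le CL^{-1/2}.
\]
Here we first change finitely many sites and then pass to the limit. The constant depends on $r$ and $\delta$, but not on $n$ or $L$. Letting $L\to\infty$ and using \eqref{contfp}, we obtain \eqref{condconv} for $L=\infty$.

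\subsection{Comparison}
Let $\fh_\pm^n$ be the rescaled heights started from $\mu_\pm^\infty$, coupled with $\fh^n$. We claim that, for large $n$ and with probability at least $1-C/r$,
\begin{equation}\label{sandwich}
\fh_-^n(0,\cdot)-2\delta\le\fh^n(0,\cdot)\le\fh_+^n(0,\cdot)+2\delta\qquad\text{on }\R,
\end{equation}
where $C$ does not depend on $r$ or $\delta$.

On $[-r,r]$ this follows from the conditioning. At $x=\pm r$ we have $\fh_+^n(0,x)\ge C_0(1+r)+C_0r$, and beyond these points $\fh_+^n(0,\cdot)$ has outward drift $2C_0$. So the upper bound can fail only if the centered part of this random walk falls below $-C_0|x|$ for some $|x|>r$. By Kolmogorov's inequality on dyadic intervals, this has probability at most $C/r$. The lower bound is proved in the same way.

The coupling preserves \eqref{sandwich} at all later times, up to a rounding error $|a|$. As $r\to\infty$ and $\delta\to0$, the functions $\mathfrak f_\pm^\infty$ converge to $f$ locally uniformly. With probability tending to one, they are also bounded by $C(1+|x|)$, where $C$ does not depend on $r$. By \eqref{contfp}, both $\fh(t,x;\mathfrak f_\pm^\infty)$ converge in probability to $\fh(t,x;f)$. Combining this with \eqref{condconv} and \eqref{sandwich} completes the proof.\qed

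\end{document}
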